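\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\Gr}{G^{\mathrm{ret}}}
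\newcommand{\Ga}{G^{\mathrm{adv}}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[A Decay Trichotomy for KP I]{A Decay Trichotomy for the Kadomtsev-Petviashvili I Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the decay rate of every finite-energy solution of the KP I equation with smooth, compactly supported initial data. No smallness or genericity is assumed. The supremum norm is either of exact order $t^{-1}$, or asymptotic to $2\bigl((2n-1)(\log t)/48t\bigr)^{2/3}$ for a positive integer $n$, or bounded away from zero. The second case occurs at the threshold of lump formation, where the solution develops a soliton front along a parabola. The proof rests on an explicit formula for the solution, which replaces the nonlocal Riemann-Hilbert problem and remains valid at spectral singularities.
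\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how fast localized solutions of the Kadomtsev-Petviashvili I equation
\begin{equation}\label{KP}
u_t+6uu_x+u_{xxx}=3\diff_x^{-1}u_{yy},\qquad u(0,x,y)=u_0(x,y),
\end{equation}
decay when there is no restriction on their size. With $v=\diff_x^{-1}u_y$, equation \eqref{KP} expresses the compatibility of the linear equations
\begin{align}
(i\diff_y+\diff_x^2+u)\Phi&=0,\label{Ly}\\
(\diff_t+4\diff_x^3+6u\diff_x+3u_x-3iv)\Phi&=0.\label{Lt}
\end{align}
The inverse scattering method for this pair is due to Manakov \cite{Ma} and Fokas-Ablowitz \cite{FA}, and was made rigorous for small data by Zhou \cite{Zh} and Fokas-Sung \cite{FS}. It recovers $u$ from a nonlocal Riemann-Hilbert problem. For large data the scattering solutions of \eqref{Ly} may have poles in the spectral parameter. Nonreal poles correspond to lumps. At real poles, or spectral singularities, the jump of the Riemann-Hilbert problem is itself singular. Pelinovsky and Sulem \cite{PS} analyzed the bifurcation of eigenvalues for \eqref{Ly} and predicted a threshold for the generation of lumps.

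Large-time asymptotics in the oscillatory region were computed formally by Manakov, Santini and Takhtajan \cite{MST}. The work closest to ours is that of Donmazov, Liu and Perry \cite{DLP}. For small data in a weighted Sobolev space they prove that $u=O(t^{-1})$ away from the parabola $x=y^2/12t$, and that $u=O(t^{-2/3})$ near it. For KP II, which has no lumps, see Wu \cite{Wu} and Chen \cite{Ch}.

On the PDE side, Hayashi-Naumkin \cite{HN} and Harrop-Griffiths, Ifrim and Tataru \cite{HIT} obtained $t^{-1}$ decay of $u_x$ for small localized data. For large data, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} proved local decay along sequences of times in regions which contain no lumps. Ionescu, Kenig and Tataru \cite{IKT} proved global well-posedness in the energy space. We consider all smooth, compactly supported elements of that space, namely
\[
u_0\in\mathcal D=\{\diff_xw_0:\ w_0\in C_c^\infty(\R^2;\R)\}.
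\]
By \cite[Theorem 1.1]{IKT} there is a unique global solution for which all $x$-derivatives of $u$ and $v$ lie in $C(\R;L^2)$. It conserves $\|u\|_2$ and the energy $\int(u_x^2+3v^2-2u^3)$, and $\|u_x\|_2+\|v\|_2+\|u\|_3$ is bounded in time. Since all $x$-derivatives of $u$ are bounded on bounded time intervals, the usual energy estimates (cf.\ \cite{IN}) also propagate $y$-derivatives. Duhamel's formula for $w=\diff_x^{-1}u$ then gives
\begin{equation}\label{reg}
u,v,w\in C(\R;H^j(\R^2))\quad\text{for all }j.
\end{equation}

To state our results, fix a square $\Omega=(-L,L)^2$ containing the support of $u_0$, and denote its points by $z=(a,b)$. Let $q$ be multiplication by $u_0$ on $\cH=L^2(\Omega)$. Put $e_k(z)=e^{i(ka-k^2b)}$ and, for $\imag k\le0$,
\begin{equation}\label{Gk}
G_k(z)=-\frac i{2\pi}\int_k^{k+\infty}e_l(z)\,dl\quad(b>0),\qquad
G_k(z)=\frac i{2\pi}\int_{k-\infty}^ke_l(z)\,dl\quad(b<0).
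\end{equation}
This is the Green's function of $i\diff_y+\diff_x^2$ used in inverse scattering. It acts on $\cH$ by convolution, and the scattering solution of \eqref{Ly} at time zero is
\[
\psi(k)=(1+G_kq)^{-1}e_k .
\]
The \emph{exceptional set} is
\[
Z=\{k:\ \imag k\le0,\ 1+G_kq\text{ is not invertible}\}.
\]
We will see that $Z$ is finite, that $\psi$ is meromorphic in $\C$, and that $\psi$ has a pole, of order $n(k_0)\ge1$, at each real $k_0\in Z$. We will prove:

\begin{theorem}\label{thm:main}
Let $u_0\in\mathcal D$ be nonzero. The following hold as $t\to+\infty$.
\begin{enumerate}[(i)]
\item If $Z$ is empty, then $t^{-1}\lesssim\|u(t)\|_{L^\infty(\R^2)}\lesssim t^{-1}$.
\item If $Z$ is nonempty and real, and $n=\max_{k_0\in Z}n(k_0)$, then
\[
\|u(t)\|_{L^\infty(\R^2)}=(2+o(1))\left(\frac{2n-1}{48}\,\frac{\log t}{t}\right)^{2/3}.
\]
\item If $Z$ contains a nonreal point, then $\|u(t)\|_{L^\infty(\R^2)}\gtrsim1$.
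\end{enumerate}
\end{theorem}

\begin{proof}
The three parts are proved in \S\ref{sec:none}, \S\ref{sec:real} and \S\ref{sec:nonreal}.
\end{proof}

The main point is (ii). Its constant depends on the initial data only through an integer. It is the height of a KdV soliton which forms slightly ahead of the parabola and extends along it for a distance of almost $t^{1-1/6n}$.

\begin{theorem}\label{thm:front}
Let $u_0\in\mathcal D$, let $k_0\in Z$ be real, and put $n=n(k_0)$. Let $\frac1{6n}<\rho\le\frac13$, and let $y=y(t)$ satisfy $|y/12t-k_0|+t^{-1/3}=t^{-\rho+o(1)}$. There is
\[
\kappa=\kappa(t)=(1+o(1))\left(\frac{6n\rho-1}{48}\,\frac{\log t}t\right)^{1/3}
\]
such that, locally uniformly in $s\in\R$,
\[
\lim_{t\to\infty}\kappa^{-2}\,u\Bigl(t,\ \frac{y^2}{12t}+12\kappa^2t+\frac s\kappa,\ y\Bigr)=2\sech^2s .
\]
\end{theorem}

The middle case does occur, and it is met as soon as one leaves case (i).

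\begin{corollary}\label{cor}
If $u_0\in\mathcal D$ and $\int u_0^3>0$, there is $\lambda_*\in(0,\infty)$ such that $\lambda u_0$ belongs to case (i) for $0<\lambda<\lambda_*$, and $\lambda_*u_0$ belongs to case (ii).
\end{corollary}

These results come from a formula for the solution in which $Z$ plays no part. For $t>0$ let
\[
\theta(k)=\theta(k;x,y,t)=kx-k^2y+4k^3t,
\]
\[
\sigma=(12t)^{1/3},\qquad k_c=\frac y{12t},\qquad X=\frac1\sigma\Bigl(x-\frac{y^2}{12t}\Bigr).
\]
Define functions of $(x,y,t)$ by $A=\sigma^{-1}e^{i\theta(k_c)}\Ai(X)$, $B=\sigma^{-1}e^{i\theta(k_c)}\Bi(X)$, and
\begin{equation}\label{Apm}
A_\pm=\frac{A\pm iB}2=\frac1{2\pi}\int_{\gamma_\pm}e^{i\theta(k)}\,dk .
\end{equation}
Here $\gamma_-$ runs from $-\infty$ to $-i\infty$, and $\gamma_+$ runs from $-i\infty$ to $+\infty$. For fixed $y,t$ and $f\in\cH$ put
\[
(\cA f)(x)=\int_\Omega A(x-a,y-b,t)f(z)\,dz,
\]
and define $\cB$ and $\cA_\pm$ in the same way. Let $\Gr$ be the retarded Green's function of $i\diff_y+\diff_x^2$, and let
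\[
T=q(1+\Gr q)^{-1}=q-q\Gr q+q\Gr q\Gr q-\cdots .
\]
This series converges for data of any size.

\begin{theorem}\label{thm:formula}
Let $u_0\in\mathcal D$, $t>0$ and $y\in\R$. Let $F(x,x')$ be the kernel of
\[
F=i\cA_-T\cA_+^*-i\cA_+T^*\cA_-^*,
\]
and let $\chi=\mathbf 1_{(-\infty,x)}$. For every $x$ the operator $I+\chi F\chi$ is positive and invertible on $L^2(-\infty,x)$, and $u(t,x,y)=2\diff_xp$, where
\begin{equation}\label{p}
p=F(x,x)-\bigl\langle(I+\chi F\chi)^{-1}\chi F(\cdot,x),\ \chi F(\cdot,x)\bigr\rangle .
\end{equation}
\end{theorem}

\begin{remark}
Formally, $u=2\diff_x^2\log\det(I+\chi F\chi)$. Expressions of this form have been known to solve KP since Zakharov and Shabat \cite{ZS}. What is new is the kernel which solves the Cauchy problem. It requires neither a triangular factorization of the scattering operator nor discrete spectral data. Quastel and Rodriguez \cite{QR} recently gave a formula of this type for KP II, and remarked that their path integral representation does not seem to extend to KP I. In its use here, Theorem \ref{thm:formula} resembles G\'erard's formula for the Benjamin-Ono equation \cite{Ge,GGM}.
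\end{remark}

\begin{remark}
The scale $(\log t/t)^{2/3}$ is that of the collisionless shock for KdV \cite{AS,DVZ}, which is an oscillatory wave train behind the self-similar region. The front of Theorem \ref{thm:front} lies ahead of that region. It is produced by an expression close to the Calogero-Degasperis solution $2\diff_x^2\log(1+c\sigma^{-1}\int_X^\infty\Ai^2)$ of cylindrical KdV \cite{CD}. Curved asymptotic solitons were previously obtained for special non-localized KP solutions; see \cite{BKK}.
\end{remark}

\begin{remark}
Part (i) removes the loss near the parabola in \cite{DLP}, for data which may be large but are more localized than theirs. In case (iii) we prove only the absence of decay, and we do not describe the lumps.
\end{remark}

The paper is arranged as follows. In \S\ref{sec:scatt} we study the poles of the scattering solutions. Theorem \ref{thm:formula} is proved in \S\ref{sec:formula}, where it is also rewritten as an integral equation on $\Omega$. We estimate this equation uniformly in $(x,y)$ in \S\ref{sec:est}, and derive the asymptotics in \S\ref{sec:asy}. Appendix \ref{app} contains a lemma on derivatives of Airy functions.

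\subsection{Notation}
We write $\ang X=(1+X^2)^{1/2}$ and $\widehat h(k)=\int e^{-ikx}h(x)\,dx$. Inner products are linear in the first argument. The projections of $L^2(\R)$ onto frequencies below and above $k$ are $\Pi_{<k}$ and $\Pi_{>k}$. The cutoff $\chi$ always refers to the observation point $x$. Implied constants may depend on $u_0$. In \S\S\ref{sec:est}--\ref{sec:asy} they do not depend on $x$, $y$ or on $t$, which is taken large.

\section{Scattering Solutions}\label{sec:scatt}

\begin{lemma}\label{lem:G}
Let $\imag k\le0$ and $|a|,|b|\le2L$. Then $|G_k(z)|\lesssim|e_k(z)|\,|b|^{-1/2}$. If $|k+\xi|\ge M\ge1$ for all real $\xi$ with $\xi b>0$, then
\[
|G_k(z)|\lesssim|e_k(z)|\,M^{-1/4}|b|^{-3/4}.
\]
For a real interval $J$, the integral $\int_Je_l(z)\,dl$ is $O(|b|^{-1/2})$, and it is $O(M^{-1/4}|b|^{-3/4})$ if $|l|\ge M$ on $J$.
\end{lemma}

\begin{proof}
Up to a constant, $G_k/e_k=\int_{\xi b>0}e^{i\xi a-i\xi(\xi+2k)b}d\xi$. The modulus of the integrand is monotone and at most one, so van der Corput's lemma gives the first bound. This implies the second if $M|b|\le2L$. If $M|b|>2L$, the derivative of the phase has modulus at least $|k+\xi||b|$, and integration by parts gives $O(1/M|b|)$. The same proof applies to $\int_Je_l$.
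\end{proof}

We say that an operator $V$ on $\cH$ is of \emph{Volterra type} if its kernel is $O(|b-b'|^{-1/2})$ and vanishes either for $b<b'$ or for $b>b'$. As for Abel's equation, the Neumann series for $(1+Vq)^{-1}$ then converges, with a bound depending only on $q$ and the implied constant.

By Lemma \ref{lem:G}, $G_k$ is compact, and $e_k^{-1}G_ke_k$ differs by $O(|k|^{-1/4})$ from an operator of Volterra type. Hence $Z$ is bounded. Moreover
\begin{equation}\label{dG}
\diff_kG_k=\frac i{2\pi}\ang{\,\cdot\,,e_{\bar k}}\,e_k ,
\end{equation}
so $G_k$ extends to an entire function. By the analytic Fredholm theorem $Z$ is finite, and
\[
T_k=q(1+G_kq)^{-1}
\]
is meromorphic. For some $N_0$ we have, on compact subsets of $\imag k\le0$,
\begin{equation}\label{N0}
\|(1+G_kq)^{-1}\|\lesssim1+\dist(k,Z)^{-N_0}.
\end{equation}

Define $E:L^2(\R)\to\cH$ by $(Eh)(z)=(e^{ib\diff_x^2}h)(a)$. The kernel of $EE^*$ is $\frac1{2\pi}\int e_l(z-z')\,dl$, so $E$ is compact. The kernel of $\Gr$ is $-i\mathbf 1_{b>b'}$ times this kernel, and $\Ga=(\Gr)^*=\Gr+iEE^*$. Both are of Volterra type. The resolvent identity gives
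\begin{equation}\label{optical}
T-T^*=iTEE^*T^* .
\end{equation}
The solution of \eqref{Ly} at $t=0$ which equals $e^{iy\diff_x^2}h$ for $y<-L$ equals $e^{iy\diff_x^2}Sh$ for $y>L$, where $S=I+iE^*TE$ is unitary. For real $k$,
\begin{equation}\label{Greal}
G_k=\Gr+iE\Pi_{<k}E^*,\qquad G_k^*=\Gr+iE\Pi_{>k}E^* .
\end{equation}

For the rest of this section fix a real $k_0\in Z$. Put $\zeta=k-k_0$ and expand $e_k=\sum_{j\ge0}\zeta^j\eps_j$. Then
\begin{equation}\label{Gexp}
G_k-G_{k_0}=\frac i{2\pi}\sum_{j,m\ge0}\frac{\zeta^{j+m+1}}{j+m+1}\ang{\,\cdot\,,\eps_m}\,\eps_j .
\end{equation}
The Fourier transform of $E^*g$ is the entire function $\ang{g,e_{\bar k}}$, so $E^*g=0$ exactly when $g$ is orthogonal to every $\eps_j$. Since $1+q\Gr$ is invertible, \eqref{Greal} shows that
\begin{equation}\label{inj}
E^*\text{ is injective on }\ker(1+qG_{k_0})\text{ and on }\ker(1+qG_{k_0}^*).
\end{equation}

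The next lemma says that, whatever the multiplicity of $k_0$, the operator $T_k$ acts like a simple pole on waves whose frequency is within $O(|\zeta|)$ of $k_0$. The proof adapts the argument which gives the order of vanishing of a tau function \cite{SW}.

\begin{lemma}\label{lem:jets}
For all $j,m\ge0$ we have $\ang{T_k\eps_j,\eps_m}=O(|\zeta|^{-j-m-1})$ as $\zeta\to0$.
\end{lemma}

\begin{proof}
By meromorphy we may take $\zeta>0$. By \eqref{inj} there is $N'$ such that the $\eps_\nu$ with $\nu<N'$ span the cokernel of $1+G_{k_0}q$, and the functionals $\ang{q\,\cdot\,,\eps_\nu}$ with $\nu<N'$ separate its kernel. Take $N>\max(j,m,N_0+N')$. Let $\Sigma$ be the set of $(d,c)\in\C^N\times\C^N$ for which there is $\varphi\in\cH$ with
\[
(1+G_{k_0}q)\varphi=\sum_{\nu<N}d_\nu\eps_\nu,\qquad c_\nu=\ang{q\varphi,\eps_\nu}\quad(0\le\nu<N).
\]
Since $1+G_{k_0}q$ has index zero, $\dim\Sigma=N$.

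Rescale by $\tilde d_\nu=\zeta^{-\nu-1/2}d_\nu$ and $\tilde c_\nu=\zeta^{\nu+1/2}c_\nu$. The $2N$ exponents are distinct. Using a basis of $\Sigma$ in echelon form, we see that the rescaled space converges to an $N$-dimensional coordinate subspace as $\zeta\to0$. Let $\mathsf H=(1/(\nu+\nu'+1))$ be the Hilbert matrix. All its minors are nonzero Cauchy determinants, so $(\tilde d,\tilde c)\mapsto\tilde d+\frac i{2\pi}\mathsf H\tilde c$ is injective on every such subspace. Thus, for small $\zeta$,
\begin{equation}\label{coerc}
|\tilde c|\lesssim\bigl|\tilde d+\tfrac i{2\pi}\mathsf H\tilde c\bigr|\qquad\text{on }\Sigma .
\end{equation}

Now let $\varphi=(1+G_kq)^{-1}\eps_j$ and $c_\nu=\ang{q\varphi,\eps_\nu}$. Define $d$ by $(\tilde d+\frac i{2\pi}\mathsf H\tilde c)_\nu=\zeta^{-j-1/2}\delta_{\nu j}$. By \eqref{N0} and \eqref{Gexp},
\[
(1+G_{k_0}q)\varphi=\sum_{\nu<N}d_\nu\eps_\nu+O(\zeta^{N-N_0}).
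\]
We obtain a point of $\Sigma$ by changing $\varphi$ and the $d_\nu$ with $\nu<N'$ by $O(\zeta^{N-N_0})$. This changes $(\tilde d,\tilde c)$ by $O(1)$. Hence \eqref{coerc} gives $|\tilde c_m|\lesssim\zeta^{-j-1/2}$, as claimed.
\end{proof}

\begin{lemma}\label{lem:poles}
Let $f(k)=T_ke_k=q\psi(k)$. There are integers $n(k_0)=n_1>\dots>n_d\ge1$ and vectors $f_1,\dots,f_d\in\cH$, with $d\ge1$ and $E^*f_1,\dots,E^*f_d$ linearly independent, such that
\begin{align}
f(k)&=\sum_{\nu=1}^d\zeta^{-n_\nu}(1+O(\zeta))f_\nu+O(1),\label{f.exp}\\
\zeta^jT_k\eps_j&=\sum_{\nu=1}^dO(\zeta^{-n_\nu})f_\nu+O(1)\qquad(j\ge0),\label{T.exp}
\end{align}
where the coefficients of the $f_\nu$ are scalars. Moreover, for $j\ge1$,
\begin{equation}\label{wedge}
T_ke_k\wedge T_k\diff_ke_k\wedge\dots\wedge T_k\diff_k^{j-1}e_k=f\wedge\diff_kf\wedge\dots\wedge\diff_k^{j-1}f .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dG},
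\begin{equation}\label{Riccati}
\diff_kT_k=-\frac i{2\pi}\ang{T_k\,\cdot\,,e_{\bar k}}\,f(k),
\end{equation}
and \eqref{wedge} follows by induction. If $f$ were holomorphic at $k_0$, then \eqref{Riccati} would be a linear equation for $T_k$ with holomorphic coefficients. Then $(1+G_kq)^{-1}=1-G_kT_k$ would be holomorphic at $k_0$, which is false. So $f$ has a pole, and its order is that of $\psi=e_k-G_kf$.

List the coefficients of the principal part of $f$, starting from the most singular, and keep those which are independent of the earlier ones. This gives \eqref{f.exp}. Lemma \ref{lem:jets} and \eqref{Gexp} show that $(1+G_{k_0}q)\psi(k)=e_k-(G_k-G_{k_0})f(k)$ is bounded. Hence $f_\nu\in\ker(1+qG_{k_0})$, and the $E^*f_\nu$ are independent by \eqref{inj}. Lemma \ref{lem:jets} also gives $\ang{T_k\eps_j,e_{\bar k}}=O(\zeta^{-j-1})$. Integrating the Laurent series of \eqref{Riccati} term by term yields \eqref{T.exp}.
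\end{proof}

\section{The Reconstruction Formula}\label{sec:formula}

In this section $t>0$ is fixed. By \eqref{reg}, equations \eqref{Ly} and \eqref{Lt} generate compatible unitary evolutions on $L^2(\R_x)$, which preserve the Schwartz class. Given $h\in L^2(\R)$, let $\Phi(x,y,s)$ be their joint solution which equals $e^{iy\diff_x^2}h$ for $s=0$ and $y<-L$. Put $Uh=\Phi(\cdot,y,t)$. For $u=0$ this operator is the Fourier multiplier $U_0$ with symbol $e^{i(4k^3t-k^2y)}$, and $\cA=U_0E^*$.

Take $\gamma_\pm$ along the coordinate axes. Then $\cA_+-U_0\Pi_{>0}E^*$ has a smooth kernel which is $O(1/|x|)$ as $x\to-\infty$, and $\cA_-=\cA-\cA_+$. So the operators $\chi\cA_\pm$ are compact and norm continuous in $(x,y)$. We will show that
\[
\cK=(U_0+i\cA_-TE)\,U^{-1}
\]
is a triangular factor of $I+F$.

\begin{lemma}\label{lem:compact}
We have $\chi\cK\cK^*\chi=\chi(I+F)\chi$, and $\chi(\cK-I)$ is compact.
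\end{lemma}

\begin{proof}
By \eqref{optical},
\[
\cK\cK^*-I=i\cA_-T\cA^*-i\cA T^*\cA_-^*-i\cA_-(T-T^*)\cA_-^*=F .
\]
It remains to see that $U-U_0$ is compact. For the evolution in $y$ at time zero, the difference from the free evolution is $ie^{iy\diff_x^2}E^*\mathbf 1_{b<y}TE$, which is compact. For the evolution $V$ in time, the difference is
\[
-\int_0^tV(t,s)(6u\diff_x+3u_x-3iv)e^{-4s\diff_x^3}\,ds .
\]
We have $u\in L^2_xL^\infty_s$, and $\|\diff_xe^{-4s\diff_x^3}h\|_{L^\infty_xL^2_s}\lesssim\|h\|_2$ by \cite{KPV}. So the map $h\mapsto(6u\diff_x+3u_x-3iv)e^{-4s\diff_x^3}h$ is bounded into $L^2([0,t]\times\R)$, and is the norm limit of its truncations to bounded $x$-intervals. The map $h\mapsto V(\cdot,t)h$ is bounded into $L^2_sH^1_{\rm loc}$ by Kato's smoothing estimate \cite{Ka}. By the equation and the Aubin-Lions lemma it is compact into $L^2_sL^2_{\rm loc}$. Its adjoint is the Duhamel integral above, and the lemma follows.
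\end{proof}

\subsection{Triangularity}

At positive times we need scattering solutions only far from the real axis.

\begin{lemma}\label{lem:Jost}
There is $\eta>0$ such that, for $\imag l\le-\eta$ and $0\le s\le t$, equations \eqref{Ly}--\eqref{Lt} have a solution $e^{i\theta(l;x,y,s)}\mu(l;x,y,s)$ which is analytic in $l$, equals $\psi(l)$ at $s=0$, and satisfies
\[
\mu=1+\int e^{i\xi x}\tilde m(l;\xi,y,s)\,d\xi,\qquad\int\ang\xi^3\sup_l|\tilde m(l;\xi,y,s)|\,d\xi\le\frac1{10}.
\]
\end{lemma}

\begin{proof}
Write $u=\int e^{i\xi x}\tilde u\,d\xi$, and similarly for $w$. As in \cite{Zh} we solve $\tilde m=g_l(\tilde u+\tilde u*\tilde m)$, where
\[
g_lf(\xi,y)=i\int_{-\xi\cdot\infty}^ye^{-i\xi(\xi+2l)(y-y')}f(\xi,y')\,dy' .
\]
The kernel is dominated by $e^{-2\eta|\xi||y-y'|}$, independently of $l$. Let $\mathcal X=(L^4\cap L^\infty)_yL^1_\xi$. Since $|\tilde u|=|\xi\tilde w|$, Young's inequality gives $\|\sup_l|g_l\tilde u|\|_{\mathcal X}\lesssim\eta^{-1}$. Convolution with $|\tilde u|$ maps $\mathcal X$ to $L^{4/3}_y(L^1\cap L^2)_\xi$, and
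\[
\int e^{-2\eta|\xi||y|}|f(\xi)|\,d\xi\lesssim\min\bigl(1,|\eta y|^{-1/2}\bigr)\|f\|_{L^1\cap L^2}.
\]
By the Hardy-Littlewood-Sobolev and H\"older inequalities, the operator dominating $g_l(\tilde u*\cdot)$ has norm $O(\eta^{-1/4})$ on $\mathcal X$. The same bounds hold with the weight $\ang\xi^3$. For large $\eta$ the Neumann series gives a solution of \eqref{Ly} with the stated estimate.

Next, $u_s$ is a sum of $x$- and $y$-derivatives of functions in $C(\R;H^\infty)$, and $g_l\diff_yf=if-i\xi(\xi+2l)g_lf$. So $g_l\tilde u$, and hence $\tilde m$, is $C^1$ in $s$ with values in $\mathcal X$. Apply the operator in \eqref{Lt} to $e^{i\theta}\mu$ and divide by $e^{i\theta}$. The partial Fourier transform $\tilde n$ of the result lies in $\mathcal X$. By compatibility, $\tilde n-g_l(\tilde u*\tilde n)$ has the form $c(\xi)e^{-i\xi(\xi+2l)y}$. This belongs to $\mathcal X$ only if $c=0$. Therefore $\tilde n=0$.
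\end{proof}

\begin{proposition}\label{prop:causal}
If $g\in L^2(\R)$ vanishes on $(-\infty,x_0)$, then so does $\cK g$.
\end{proposition}

\begin{proof}
We may assume that $g=Uh\in C_c^\infty(x_0,\infty)$. Then $h_+=h$ and $h_-=Sh$ are Schwartz functions, and $\widehat h_--\widehat h_+=i\ang{TEh,e_{\bar k}}$. Put $\theta^0=\theta(\cdot\,;x_0,y,t)$. We claim that $\widehat h_\pm$ extends analytically to $\imag k<0$, and that $e^{i\theta^0}\widehat h_\pm$ is bounded in the quadrant $\pm\real k\ge0$, $\imag k\le0$. Granting this,
\[
(\cK g)(x)=\frac1{2\pi}\sum_\pm\int_{\gamma_\pm}e^{ik(x-x_0)}e^{i\theta^0(k)}\widehat h_\pm(k)\,dk .
\]
For $x<x_0$ both integrals vanish: insert $e^{\mp\epsilon k}$, apply Cauchy's theorem, and let $\epsilon\downarrow0$. We prove the claim for $h_+$. The proof for $h_-$ is symmetric and uses $y'>L$ in Step 2.

\emph{Step 1.} Consider the operator
\[
\varphi\mapsto\frac1{2\pi}\int_{\R-i\eta}e^{ilx}\mu(l;x,y,t)\widehat\varphi(l)\,dl .
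\]
By Lemma \ref{lem:Jost} it is within $1/2$ of the identity on $e^{\eta x}H^3(\R)$. By the Paley-Wiener theorem it preserves support in $[x_0,\infty)$. So $g$ is the image of a function $\varphi\in e^{\eta x}H^3$ supported in $[x_0,\infty)$. The function $\phi(l)=e^{ilx_0}\widehat\varphi(l)$ is bounded and analytic for $\imag l\le-\eta-1$. Put
\[
\Psi(x,y',s)=\frac1{2\pi}\int_{\R-i\eta}e^{i\theta(l;x,y',s)-i\theta^0(l)}\mu(l;x,y',s)\phi(l)\,dl .
\]
For $s<t$ the integrand has Gaussian decay, and $\Psi$ solves \eqref{Ly}--\eqref{Lt}. Also $\Psi(\cdot,y,s)\to g$ in $e^{\eta x}H^3$ as $s\uparrow t$.

We check that $\Psi=\Phi$ at $s=0$. The weight $\omega=(1+e^{2\eta x})^{-1}$ is decreasing, so at $y'=y$ equation \eqref{Lt} gives
\[
\frac d{ds}\int\omega|\Psi-\Phi|^2dx\ge-C\int\omega|\Psi-\Phi|^2dx .
\]
Thus $\Psi(\cdot,y,0)=\Phi(\cdot,y,0)$. At $s=0$ the difference solves \eqref{Ly}, which has a compactly supported potential, and it grows at most exponentially in $x$. Testing against free Gaussian solutions shows that it satisfies Duhamel's formula. So it lies in $L^2_x$, and vanishes for all $y'$.

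\emph{Step 2.} For $s=0$ and $y'<-L$, formula \eqref{Gk} gives
\[
\psi(l)=e_l-\frac i{2\pi}\int_{l-\infty}^l\ang{q\psi(l),e_{\bar k}}\,e_k\,dk .
\]
Insert this in $\Psi$ and interchange the integrals, which converge absolutely. We find that $\Phi(\cdot,y',0)\in e^{\eta x}L^2$, and the same holds with any larger $\eta$. So $e^{-ik^2y'}\widehat h_+(k)$ is analytic for $\imag k<0$, and is bounded and continuous on each strip $-C\le\imag k\le0$. For $\imag k\le-\eta-2$ the computation gives
\begin{multline}\label{hplus}
e^{i\theta^0(k)}\widehat h_+(k)\\
=\phi(k)-\frac i{2\pi}\int_\Omega u_0(z)\int_k^{k+\infty}e^{i\theta^0_z(k)-i\theta^0_z(l)}\mu(l;z,0)\phi(l)\,dl\,dz,
\end{multline}
where $\theta^0_z=\theta(\cdot\,;x_0-a,y-b,t)$.

\emph{Step 3.} Let $k=k_1-ik_2$ and $l=k+\xi$. The exponential in \eqref{hplus} has modulus
\[
\exp\bigl(k_2\xi\,[\,2(y-b)-12t(2k_1+\xi)\,]\bigr).
\]
Hence \eqref{hplus} is bounded for $k_1\ge(|y|+L)/12t$. For the remaining $k_1\ge0$ and large $k_2$, integrate first from $k$ to $k+i$ and then horizontally. On the vertical segment the modulus decreases from $1$ to $e^{-12tk_2^2+O(k_2)}$, and the horizontal integral regains only $e^{O(k_2)}$. So $e^{i\theta^0}\widehat h_+$ is bounded for $k_1\ge0$, $k_2\ge\eta+2$. In the half-strip $k_1\ge0$, $0\le k_2\le\eta+2$ it is $O(e^{C|k|^2})$, and it is bounded on the boundary. The Phragm\'en-Lindel\"of theorem completes the proof.
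\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The first part is the usual argument for triangular factorizations \cite{GK}. Work on a fixed left half-line. There $K=\cK-I$ is compact, so $\|\mathbf 1_JK\mathbf 1_J\|$ is small if the interval $J$ is short or far to the left. For a fine partition, $\cK$ is therefore block triangular with invertible diagonal blocks. Hence $\cK^{-1}=I+\Lambda$, with $\Lambda$ compact and triangular, and $I+F=\cK\cK^*$ is positive and invertible.

From $(I+\Lambda)(I+F)=\cK^*$ we obtain, for $J=(x,x+\epsilon)$,
\[
\mathbf 1_J\Lambda\chi=-(I+\mathbf 1_J\Lambda\mathbf 1_J)\,\mathbf 1_JF\chi\,(I+\chi F\chi)^{-1}.
\]
Sum over a partition of a bounded interval and let the mesh tend to zero. Then $\max\|\mathbf 1_J\Lambda\mathbf 1_J\|\to0$, and the rows $F(x,\cdot)$ are continuous with values in $L^2$. It follows that $\Lambda$ has a kernel, which solves the Gelfand-Levitan equation
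\[
\Lambda(x,x')+F(x,x')+\int_{-\infty}^x\Lambda(x,s)F(s,x')\,ds=0,\qquad x'\le x .
\]
This kernel is continuous in $x'\le x$ and in $y$, and $\Lambda(x,x)=-p$. On bounded intervals $K$ is the Volterra resolvent of $\Lambda$. So $K$ also has a continuous kernel for $x'\le x$, and $K(x,x)=p$.

For every $h$, the function $Uh$ solves \eqref{Ly} at time $t$, while $\cK Uh$ solves the free equation. In the sense of distributions, therefore,
\[
\bigl(i\diff_y+\diff_x^2-\diff_{x'}^2-u(t,x',y)\bigr)\bigl(\delta(x-x')+K(x,x')\mathbf 1_{x'<x}\bigr)=0 .
\]
Test against $\varphi(\frac{x+x'}2,y)\,\varphi_0(\frac{x-x'}\epsilon)$, where $\varphi_0=1$ near $0$, and let $\epsilon\to0$. The result is $u=2\frac d{dx}K(x,x)=2\diff_xp$.
\end{proof}

\subsection{An Integral Equation on $\Omega$}

Put $G^s=\frac12(\Gr+\Ga)$ and
\[
H=G^s+\tfrac12\cA^*\chi\cB,\qquad N_A=\cA^*(1-\chi)\cA,\qquad N_B=EE^*+\cB^*\chi\cB .
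\]
The operators $N_A$ and $N_B$ are nonnegative. On $\cH\oplus\cH$ define
\[
\bG=\begin{pmatrix}H&-\frac12N_A\\ \frac12N_B&H^*\end{pmatrix}=\bG_0+\mathbf b\chi\mathbf a,
\]
where
\[
\bG_0=\begin{pmatrix}G^s&-\frac12EE^*\\ \frac12EE^*&G^s\end{pmatrix},\qquad
\mathbf a=(\cB,\ \cA),\qquad\mathbf b=\frac12\begin{pmatrix}\cA^*\\ \cB^*\end{pmatrix}.
\]
The operator $\bG_0$ acts as $\Gr$ on vectors $(f,if)$ and as $\Ga$ on vectors $(f,-if)$. Hence $\bT_0=q(1+\bG_0q)^{-1}$ exists and $F=\mathbf a\bT_0\mathbf b$. It follows that $\bT=q(1+\bG q)^{-1}$ exists, and that
\begin{equation}\label{TF}
\bT=\bT_0-\bT_0\mathbf b\chi(I+\chi F\chi)^{-1}\chi\mathbf a\bT_0,\qquad
(I+\chi F\chi)^{-1}=I-\chi\mathbf a\bT\mathbf b\chi .
\end{equation}
By positivity,
\begin{equation}\label{mono}
\|(I+\chi F\chi)^{-1}\|\text{ is a nondecreasing function of }x .
\end{equation}

Let $\alpha(z)=\overline{A(x-a,y-b,t)}$ and $\beta(z)=\overline{B(x-a,y-b,t)}$. Put $\nabla=\diff_x+ik_c$ and
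\[
p_{mj}=\tfrac12\bigl\langle\bT\nabla^j(\alpha,\beta),\ \nabla^m(\beta,\alpha)\bigr\rangle .
\]
Then $p=p_{00}$ by \eqref{p} and \eqref{TF}. The operator $\diff_x\bG=\frac12\ang{\,\cdot\,,(\beta,\alpha)}(\alpha,\beta)$ has rank one, so
\begin{equation}\label{pmj}
p=\tr(\bT\,\diff_x\bG),\qquad\diff_xp_{mj}=p_{m+1,j}+p_{m,j+1}-p_{m0}\,p_{0j}.
\end{equation}
In particular,
\begin{equation}\label{u}
u=2(p_{10}+p_{01}-p_{00}^2).
\end{equation}

\section{Estimates on the Integral Equation}\label{sec:est}

Write $X_\pm=\max(\pm X,0)$ and
\[
r=\frac{\ang X^{1/2}}\sigma,\qquad\kappa=\frac{X_+^{1/2}}\sigma,\qquad k^\pm=k_c\pm\frac{X_-^{1/2}}\sigma,\qquad\Theta=\frac23X_+^{3/2}=8t\kappa^3 .
\]
The points $k^\pm-i\kappa$ are critical points of $\theta$. When $X\ge0$ they coincide, and we call this point $k_*=k_c-i\kappa$.

From now on $\gamma_+$ consists of two rays from $k^+$. One has direction $e^{i\pi/6}$. The other has direction $-i$ if $X\ge0$, and $e^{-7\pi i/12}$ if $X<0$. The contour $\gamma_-$ is its mirror image in the line $\real l=k_c$. Expanding the cubic $\theta$ at its critical points, we find
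\begin{align}
|e^{i\theta(l)}|&\le\exp\bigl(\Theta-ct|l-k^\pm+i\kappa|^3\bigr),&&l\in\gamma_\pm,\label{desc1}\\
|e^{-i\theta(k)}|&=\exp\bigl(-\Theta-12t\kappa|k-k_c+i\kappa|^2\bigr),&&\imag k=-\kappa,\label{desc2}
\end{align}
with an absolute constant $c>0$. A subscript $z\in\Omega$ will mean that $(x,y)$ is replaced by $(x-a,y-b)$. Thus $e^{i\theta_z(k)}=e^{i\theta(k)}/e_k(z)$ and
\begin{equation}\label{Xz}
X_z=X+\sigma^{-1}\bigl(2k_cb-a-b^2/12t\bigr).
\end{equation}
We denote by $W$ the multiplication by $e^{\Theta_z}$ on $\cH$.

\subsection{The Kernels}

Let $\omega_l(s)=e^{ils}\mathbf 1_{s<0}$ for $\imag l<0$, and $\omega_l(s)=-e^{ils}\mathbf 1_{s>0}$ for $\imag l>0$. Splitting \eqref{Apm} at the real point of the contour, we see that the kernel of $\chi\cA_+$ at $(x',z)$ is
\begin{equation}\label{split}
\frac1{2\pi}\int_{k_z^+}^\infty e^{i\theta_z(l)}e^{il(x'-x)}\,dl+\frac1{2\pi}\int_{\gamma_{+,z}}e^{i\theta_z(l)}\omega_l(x'-x)\,dl .
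\end{equation}
The same holds for $\chi\cA_-$, with $(-\infty,k_z^-)$ and $\gamma_{-,z}$. Since $\|\omega_l\|_2=|2\imag l|^{-1/2}$, the second term has norm $O(\sigma^{-1/2}e^{\Theta_z})$ in $L^2(dx')$. The first term defines an operator whose Gram kernel is $O(|b-b'|^{-1/2})$, by Lemma \ref{lem:G}. Hence
\begin{equation}\label{NB}
\|\chi\cA_\pm W^{-1}\|+\|W^{-1}N_BW^{-1}\|\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $l_\pm=l_\pm(z,z')$ be the point of $\gamma_{\pm,z'}$ with imaginary part $-\kappa_z$. Then $|e_{l_\pm}(z-z')|\le e^{\Theta_{z'}-\Theta_z}$. Up to errors $O(\sigma^{-1}e^{\Theta_{z'}-\Theta_z})$, the kernels of $H$ and $N_A$ are, respectively,
\[
\frac12(G_{l_-}+G_{l_+})(z-z')\qquad\text{and}\qquad\frac1{2\pi}\int_{l_-}^{l_+}e_l(z-z')\,dl .
\]
\end{lemma}

\begin{proof}
Since $e_l(z-z')=e^{i\theta_{z'}(l)-i\theta_z(l)}$, the first assertion follows from \eqref{desc1} and \eqref{desc2}. Put
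\[
C_z(l)=\frac1{2\pi i}\int_{\R-i\kappa_z}\frac{e^{-i\theta_z(k)}}{l-k}\,dk .
\]
Write $\overline A$ as an integral of $e^{-i\theta}$ over a horizontal line. This shows that $\cA^*[\omega_l(\cdot-x)](z)$ equals $C_z(l)$, plus the residue $e^{-i\theta_z(l)}$ if $-\kappa_z<\imag l<0$. Applying $\cA^*$ to \eqref{split}, we conclude that $\cA^*\chi\cA_+$ has the kernel
\begin{equation}\label{QA}
\frac1{2\pi}\int_{l_+}^{+\infty}e_l(z-z')\,dl+\frac1{2\pi}\int_{\gamma_{+,z'}}e^{i\theta_{z'}(l)}C_z(l)\,dl .
\end{equation}
For $\cA^*\chi\cA_-$ the integrals run from $-\infty$ to $l_-$ and over $\gamma_{-,z'}$. Since $\cB=i(\cA_--\cA_+)$ and $N_A=EE^*-\cA^*\chi\cA$, the first integrals give the stated main terms.

By \eqref{desc1} it remains to show that $|C_z|\lesssim e^{-\Theta_z}$. Stein and Wainger \cite{StW} proved that $\int_{\epsilon<|s|<\epsilon'}e^{iP(s)}ds/s$ is bounded uniformly in $\epsilon,\epsilon'$ and in real cubic polynomials $P$. The kernel $1/(s\pm i\epsilon)$ differs from $\mathbf 1_{|s|>\epsilon}/s$ by $O(1)$ in $L^1$, so the Cauchy integrals of $e^{iP}$ are uniformly bounded. On the line of integration, $e^{\Theta_z-i\theta_z}$ is such an exponential times the Gaussian in \eqref{desc2}. The Gaussian is an average of exponentials with real linear phase, and the bound follows.
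\end{proof}

The identities \eqref{split} and \eqref{QA} remain true if we use the contours belonging to $z=0$ for every $z$ and $z'$. We will do so in \S\ref{sec:real}.

\subsection{Away from Exceptional Points}

\begin{proposition}\label{prop:away}
Suppose that $Z\subset\R$, and put $\Delta=\min\bigl(1,\,r+\dist(k_c,Z)\bigr)$, so that $\Delta=1$ if $Z$ is empty. There are $N_1$ and $\delta_0>0$ such that
\[
|u(t,x,y)|\lesssim t^{-1}\Delta^{-N_1}\qquad\text{whenever }\Delta\ge t^{-\delta_0}.
\]
\end{proposition}

\begin{proof}
Let $\widetilde\bG$ and $\widetilde\bT$ be obtained from $\bG$ and $\bT$ by conjugating with $\diag(W,W^{-1})$. The blocks of $\widetilde\bG$ are $WHW^{-1}$, its adjoint, $-\frac12WN_AW$ and $\frac12W^{-1}N_BW^{-1}$. The standard bounds for Airy functions give
\[
|W\nabla^j\alpha|+|W^{-1}\nabla^j\beta|\lesssim\sigma^{-1-j}\ang{X_z}^{j/2-1/4},\qquad j=0,1 .
\]
By \eqref{Xz}, $X_z$ is an affine function of $z$ up to $O(1)$. Therefore $\int_\Omega\ang{X_z}^{-1/2}\int_\Omega\ang{X_z}^{1/2}\lesssim1$, and \eqref{u} yields $|u|\lesssim t^{-1}(1+\|\widetilde\bT\|)^2$. We show that $\|\widetilde\bT\|\lesssim\Delta^{-2N_0}$. Let $M$ be a large constant.

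\medskip
(i) \emph{Either $|k_c|\ge M$ and $\sup X_z\ge0$, or $|k_c|\le M$ and $\kappa\ge M$.}
In the first case, if $X_z$ is negative somewhere, then $|X_z|\lesssim|k_c|/\sigma$ on all of $\Omega$. Whether or not this happens, $\real l_\pm=k_c(1+o(1))$. In the second case $|\imag l_\pm|\ge M/2$. By Lemmas \ref{lem:G} and \ref{lem:kernel}, in both cases $WHW^{-1}$ is within $O(M^{-1/4}+\sigma^{-1})$ of an operator of Volterra type.

On the set $\{X_z\ge0\}$ the operator $(1-\chi)\cA W$ has Hilbert-Schmidt norm $O(\sigma^{-1/2})$. On the set $\{X_z<0\}$ its Gram kernel is that of $N_A$, with $l_\pm$ real and large. The same two lemmas then show that $\|WN_AW\|\lesssim M^{-1/4}+\sigma^{-1}$. In view of \eqref{NB}, $1+\widetilde\bG q$ is a small perturbation of a triangular matrix with uniformly bounded inverse. We fix $M$ so large that $\|\widetilde\bT\|\lesssim1$.

\medskip
(ii) \emph{$|k_c|\ge M$ and $\sup X_z<0$.}
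Increase $x$ until $\sup X_z=0$. There case (i) applies with $W=1$. By \eqref{TF}, \eqref{mono} and \eqref{NB}, $\|\bT\|\lesssim1$ at the original point as well.

\medskip
(iii) \emph{$|k_c|\le M$, $X\ge0$ and $\kappa\le M$.}
Now $X_z=X+O(\sigma^{-1})$, $\Theta_z=\Theta+O(1)$ and $l_\pm=k_*+O(t^{-1/2})$. Hence $H=G_{k_*}+O(\sigma^{-1})$ and $WN_AW=O(\sigma^{-1})$. By \eqref{N0} and \eqref{NB}, the triangular matrix obtained by dropping these errors has an inverse of norm $O(\Delta^{-2N_0})$. The errors are absorbed if $\delta_0$ is small.

\medskip
(iv) \emph{$|k_c|\le M$ and $X<0$.}
Here $W$ is bounded and $k_z^\pm=k^\pm+O(t^{-1/2})$. By \eqref{split},
\[
\chi\cA_+=U_0\Pi_{>k^+}E^*+O(\sigma^{-1/2}),\qquad\chi\cA_-=U_0\Pi_{<k^-}E^*+O(\sigma^{-1/2}).
\]
So $U_0^*\chi F\chi U_0$ is $\Pi_{<k^-}S\Pi_{>k^+}$ plus its adjoint, up to $O(\sigma^{-1/2})$. For every $k\in[k^-,k^+]$ it follows that
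\[
\|\chi F\chi\|\le\|\Pi_{<k}S\Pi_{>k}\|+O(\sigma^{-1/2}).
\]
Choose a bounded such $k$ with $\dist(k,Z)\gtrsim\Delta$. By \eqref{Greal}, the operator $\Pi_{>k}S\Pi_{>k}$ has the inverse $I-i\Pi_{>k}E^*T_k^*E\Pi_{>k}$ on the range of $\Pi_{>k}$. Since $S$ is unitary, $\|\Pi_{<k}S\Pi_{>k}\|^2\le1-c\Delta^{2N_0}$. For small $\delta_0$ this gives $\|(I+\chi F\chi)^{-1}\|\lesssim\Delta^{-2N_0}$, and \eqref{TF} applies.
\end{proof}

\section{Large-Time Asymptotics}\label{sec:asy}

\subsection{No Exceptional Points}\label{sec:none}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The upper bound is Proposition \ref{prop:away}. For the lower bound we use the identity
\[
\diff_t(u^2)+\diff_x\bigl(4u^3+(u^2)_{xx}-3u_x^2+3v^2\bigr)-6\diff_y(uv)=0 .
\]
Integrate it over $[0,t]$ against a cutoff at spatial scale $Ct$. The mass of $u(t)$ outside the disc of radius $Ct$ is $O(1/C)$. For large $C$ half of the conserved mass lies inside this disc, so $\|u(t)\|_\infty\gtrsim t^{-1}$.
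\end{proof}

\subsection{Real Exceptional Points}\label{sec:real}

Fix a real $k_0\in Z$ and a small $\delta>0$. Throughout this subsection we assume that
\begin{equation}\label{core}
r+|k_c-k_0|\lesssim t^{-\delta}.
\end{equation}
We will replace $e_k$ by a Taylor polynomial of degree less than $N$. The symbol $\fn$ denotes an error which is $O(t^{-D})$, where $D$ can be made arbitrarily large by increasing $N$. For operators we mean the Hilbert-Schmidt norm. All other exponents of $t$ below are independent of $N$, so a sufficiently large $N$ can be fixed once and for all.

Suppose first that $X\ge1$. Put $R=|k_*-k_0|$, so that $X^{1/2}/\sigma=\kappa\le R\lesssim t^{-\delta}$. Define
\[
\cE:\C^N\to\cH,\qquad\cE c=\sum_{j<N}R^jc_j\eps_j .
\]
Lemma \ref{lem:jets} states that
\begin{equation}\label{local}
\|\cE^*T_{k_*}\cE\|\lesssim R^{-1}.
\end{equation}

\begin{lemma}\label{lem:expand}
For $X\ge1$ and $j=0,1$,
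\begin{gather}
e^\Theta\nabla^j\alpha,\ \ e^{-\Theta}\nabla^j\beta\ =\ \cE\,O(\sigma^{-1}\kappa^j)+\fn,\label{E1}\\
\cA^*(1-\chi)=\cE Y+e^{-\Theta}\fn,\qquad\|Y\|\lesssim\sigma^{-1/2}e^{-\Theta},\label{E2}\\
\chi\cB=U_1E^*+e^\Theta\bigl(O(\sigma^{-1/2})\,\cE^*+\fn\bigr),\label{E3}\\
H=G_{k_*}+\cE\,O(\sigma^{-1})\,\cE^*+\fn .\label{E4}
\end{gather}
Here $U_1=iU_0(\Pi_{<k_c}-\Pi_{>k_c})$ is unitary. The $m$th component of $Y:L^2(x,\infty)\to\C^N$ is integration against $R^{-m}(i\diff_{x'}-k_0)^m\overline{A(x',y,t)}$.

Moreover, there is a constant $X_0$ such that for $X\ge X_0$ the operator $T_H=q(1+Hq)^{-1}$ exists, is bounded by a power of $t$, and satisfies
\begin{equation}\label{TH}
T_H\cE=T_{k_*}\cE\,\bigl(1+O(X^{-1/2})\bigr)+\fn,\qquad\|\cE^*T_H\cE\|\lesssim R^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $e_k=\cE c(k)+O(|k-k_0|^Ne^{C|k|^2})$, where $c(k)_m=((k-k_0)/R)^m$. Since $\sigma R\ge1$, we have $|k-k_0|\le R(1+\sigma|k-k_*|)$. The weights in \eqref{desc1} and \eqref{desc2} are concentrated within $O(\sigma^{-1})$ of $k_*$ and absorb these factors.

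Insert the expansion in the contour integrals for $\overline A$ over $\R-i\kappa$ and for $B$ over $\gamma_\pm$. This gives \eqref{E1}. It also gives \eqref{E2}, because at $x'>x$ the first integrand gains the factor $e^{-\kappa(x'-x)}$. Inserting it in \eqref{split} gives \eqref{E3}. In \eqref{QA} we now have $l_\pm=k_*$, and the second term is a multiple of
\[
\int_{\gamma_\pm}\int_{\R-i\kappa}\frac{e^{i\theta(l)-i\theta(k)}}{l-k}\,\frac{e_k(z)}{e_l(z')}\,dk\,dl .
\]
On these contours $|l-k|\gtrsim|l-k_*|+|k-k_*|$, and \eqref{E4} follows.

Finally, if $G$ is replaced by $G+\cE h\cE^*$, then $T'=q(1+Gq)^{-1}$ is replaced by
\begin{equation}\label{pert}
T''=T'-T'\cE(1+h\cE^*T'\cE)^{-1}h\cE^*T',
\end{equation}
and $T''\cE=T'\cE(1+h\cE^*T'\cE)^{-1}$. In our case $h\cE^*T_{k_*}\cE=O(1/\sigma R)=O(X^{-1/2})$, and $T_{k_*}$ is bounded by a power of $t$. The error $\fn$ is absorbed by a Neumann series.
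\end{proof}

For $X\ge X_0$ we can factor
\begin{multline}\label{factor}
1+\bG q\\
=\begin{pmatrix}1+Hq&0\\ \frac12N_Bq&1+H^*q\end{pmatrix}
\begin{pmatrix}1&-\frac12(1+Hq)^{-1}N_Aq\\ 0&1+\frac14(1+H^*q)^{-1}N_BT_HN_Aq\end{pmatrix}.
\end{multline}
The last entry has the form $1+Y_1Y_2$, where $Y_2=(1-\chi)\cA q$ and $Y_2Y_1=\cM^*\cM$, with
\begin{equation}\label{M}
\cM=\frac12\begin{pmatrix}E^*\\ \chi\cB\end{pmatrix}T_H\cA^*(1-\chi).
\end{equation}
Its inverse is $1-Y_1(I+\cM^*\cM)^{-1}Y_2$, and its determinant is $\det(I+\cM^*\cM)$.

\begin{proposition}\label{prop:bounds}
Assume \eqref{core}.
\begin{enumerate}[(i)]
\item There is $D_0$ such that $|u|\lesssim t^{-2/3}$ if $e^\Theta\ge t^{D_0}$.
\item If $e^\Theta$ is bounded by a fixed power of $t$, then $|\diff_x^ju|\lesssim r^{j+1}/\ell$ for $j=0,1$. Here $\ell=\sigma\ang X$ for $X\le0$, and $\ell=1/r$ for $X\ge0$.
\end{enumerate}
In particular, $|u|\lesssim t^{-2/3}$ if $X$ is bounded above.
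\end{proposition}

\begin{proof}
(i) Conjugate $\bG$ by the constant matrix $\diag(e^\Theta,e^{-\Theta})$. By \eqref{E2}--\eqref{E4} the result is
\[
\diag(G_{k_*},G_{k_*}^*)+\cE\,O(\sigma^{-1})\,\cE^*+\fn+O(t^{-D_0}),
\]
with $\cE$ acting in each component. For large $D_0$, \eqref{local}, \eqref{pert} and \eqref{E1} give $|p_{00}|\lesssim\sigma^{-2}/R\le\sigma^{-1}$ and $|p_{10}|+|p_{01}|\lesssim\sigma^{-2}\kappa/R\le\sigma^{-2}$. Now use \eqref{u}.

(ii) For $X\ge X_0$, \eqref{factor} shows that $\bT$ is bounded by a power of $t$. By \eqref{TF}, \eqref{mono} and \eqref{NB}, the same is true for $X\le X_0$. We improve this crude bound by using the positivity of $N_A$ and $N_B$.

Let $f\in\cH$. Write $\cA f$ and $\cB f$ as integrals of $e^{i\theta(k)}\ang{f,e_{\bar k}}$ over $\gamma_\pm$, and expand the second factor at $k_c$. By \eqref{desc1} and \eqref{core}, for $|x'-x|\le\ell/2$ the function $e^{-ik_cx'}\cA f(x')$ agrees with a linear combination of $\Ai,\Ai',\dots,\Ai^{(N-1)}$, up to $\fn\|f\|$ in $C^2$. The same holds for $\cB f$ with $\Bi$. Lemma \ref{lem:Airy}(i) gives, for $m\le2$,
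\begin{equation}\label{Bern}
\begin{aligned}
|\ang{f,\nabla^m\alpha}|&\lesssim r^m\ell^{-1/2}\ang{N_Af,f}^{1/2}+\fn\|f\|,\\
|\ang{f,\nabla^m\beta}|&\lesssim r^m\ell^{-1/2}\ang{N_Bf,f}^{1/2}+\fn\|f\| .
\end{aligned}
\end{equation}
For $j\le2$ let $(1+\bG q)(\varphi_1,\varphi_2)=\nabla^j(\alpha,\beta)$, and put $g_1=q\varphi_1$, $g_2=q\varphi_2$. Pair the first equation with $g_2$ and the second with $g_1$. Since $q$ is real, the terms containing $\varphi_1$, $\varphi_2$ and $H$ cancel, and
\[
\ang{N_Bg_1,g_1}+\ang{N_Ag_2,g_2}=2\ang{g_1,\nabla^j\beta}-2\ang{\nabla^j\alpha,g_2}.
\]
As $g_1$ and $g_2$ are bounded by a power of $t$, \eqref{Bern} shows that the left side is $O(r^{2j}/\ell)$. A second application of \eqref{Bern} gives $|p_{mj}|\lesssim r^{m+j}/\ell$. Since $1/\ell\le r$, the assertion follows from \eqref{pmj}.
\end{proof}

It remains to treat large $X$ with $X\lesssim(\log t)^{2/3}$. With $n_\nu$ as in Lemma \ref{lem:poles}, define for $0\le j\le d$
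\begin{equation}\label{tau}
\tau_j=R^{-2(n_1+\dots+n_j)}\Bigl(\frac\kappa{RX^{3/2}}\Bigr)^{j(j-1)}\Bigl(\frac{e^{-2\Theta}}{\sigma X}\Bigr)^j .
\end{equation}

\begin{proposition}\label{prop:front}
There are positive constants $C_0=1,C_1,\dots,C_d$ such that, as $t\to\infty$ and $X\to\infty$ subject to \eqref{core},
\begin{gather}
p=\diff_x\log\det(I+\cM^*\cM)+o(\kappa),\label{p.det}\\
\det(I+\cM^*\cM)=(1+o(1))\sum_{j=0}^dC_j\tau_j .\label{det}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{pmj}, $p$ is the trace of the logarithmic derivative of $1+\bG q$. The second factor in \eqref{factor} contributes $\diff_x\log\det(I+\cM^*\cM)$. The first contributes
\[
2\real\tr(T_H\diff_xH)=\real\ang{T_H\alpha,\beta}=O(\sigma^{-2}/R)=O(\kappa/X),
\]
by \eqref{E1} and \eqref{TH}. This proves \eqref{p.det}.

By \eqref{T.exp} and \eqref{TH},
\[
T_H\cE c=\sum_{\nu=1}^dR^{-n_\nu}(v_\nu\cdot c)f_\nu+O(|c|)
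\]
with bounded vectors $v_\nu\in\C^N$. The same holds for $T_{k_*}\cE$, with vectors $v_\nu+o(1)$. Put
\[
P_\nu(\omega)=\sum_{m<N}v_{\nu,m}\omega^m,\qquad g_\nu(x')=P_\nu\Bigl(\frac{i\diff_{x'}-k_0}R\Bigr)\overline{A(x',y,t)} .
\]
Insert \eqref{E2} and \eqref{E3} in \eqref{M}. By \eqref{TH}, the second term of \eqref{E3} contributes $O(1/\sigma R)=o(1)$. So, in Hilbert-Schmidt norm,
\[
\cM=\frac12\begin{pmatrix}I\\ U_1\end{pmatrix}\cM_1+o(1),\qquad
\cM_1h=\sum_{\nu=1}^dR^{-n_\nu}\Bigl(\int_x^\infty g_\nu h\Bigr)E^*f_\nu .
\]
The gradient of $\log\det(I+\cM^*\cM)$ is $2\cM(I+\cM^*\cM)^{-1}$. Its Hilbert-Schmidt norm is bounded on a neighborhood of fixed radius of the operators of rank at most $d$. Therefore
\begin{equation}\label{ext}
\det(I+\cM^*\cM)=(1+o(1))\sum_{j=0}^d2^{-j}\bigl\|\textstyle\bigwedge^j\cM_1\bigr\|_{\rm HS}^2 .
\end{equation}

Let $\omega_*=(k_*-k_0)/R$. Then
\[
R^mT_{k_*}\diff_k^me_k\big|_{k=k_*}=\sum_\nu R^{-n_\nu}\bigl(P_\nu^{(m)}(\omega_*)+o(1)\bigr)f_\nu+O(1).
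\]
Compare the components along $f_1\wedge\dots\wedge f_j$ of the two sides of \eqref{wedge} at $k=k_*$. By \eqref{f.exp}, the right side gives to leading order the Wronskian of $\zeta^{-n_1},\dots,\zeta^{-n_j}$. Hence
\begin{equation}\label{Wr}
|\Wr(P_1,\dots,P_j)(\omega_*)|\longrightarrow\prod_{\nu<\nu'\le j}(n_\nu-n_{\nu'})>0 .
\end{equation}
Up to the factor $\sigma^{-1}e^{-i\theta(k_c)}$, we have $g_\nu=P_\nu(\omega_*+\epsilon(\mathsf D-1))\Ai$, where $\epsilon=-i\kappa/R$ and $\mathsf D$ is as in Lemma \ref{lem:Airy}(ii). That lemma gives the norm of every $j$-fold exterior product of the $g_\nu$. Since $R\to0$ and the $n_\nu$ are strictly decreasing, \eqref{Wr} shows that the term with indices $1,\dots,j$ dominates $\bigwedge^j\cM_1$. Its other factor $E^*f_1\wedge\dots\wedge E^*f_j$ is nonzero. Finally, $\int_x^\infty|A|^2dx'=(1+o(1))e^{-2\Theta}/(8\pi\sigma X)$. So the $j$th term of \eqref{ext} is $(C_j+o(1))\tau_j$ with $C_j>0$.
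\end{proof}

Consider a sequence of points satisfying \eqref{core}, with $t\to\infty$, $X\to\infty$ and $X\lesssim(\log t)^{2/3}$. Pass to a subsequence along which $C_j\tau_j/\sum_mC_m\tau_m$ converges to a limit $c_j$ for each $j$. By \eqref{tau},
\begin{equation}\label{sep}
\tau_{j-1}\tau_{j+1}/\tau_j^2\le X^{-3}\longrightarrow0 .
\end{equation}
So at most two of the $c_j$ are nonzero, and their indices are consecutive. Replacing $x$ by $x+s/\kappa$ multiplies $\tau_j$ by $e^{-2js}(1+o(1))$. By Proposition \ref{prop:front},
\[
\int_x^{x+s/\kappa}p\,dx'\longrightarrow\log\sum_jc_je^{-2js}.
\]
By Proposition \ref{prop:bounds}(ii), the functions $s\mapsto\kappa^{-2}u(t,x+s/\kappa,y)$ are bounded in $C^1_{\rm loc}$. Since $u=2\diff_xp$, we obtain, locally uniformly in $s$,
\begin{equation}\label{limit}
\kappa^{-2}u(t,x+s/\kappa,y)\longrightarrow2\diff_s^2\log\sum_jc_je^{-2js}.
\end{equation}
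The limit is either zero or a translate of $2\sech^2s$.

\begin{proof}[Proof of Theorem \ref{thm:front}]
Take $\delta<\rho$. For $(\log t)^{1/3}\le X\le C(\log t)^{2/3}$ we have $R=t^{-\rho+o(1)}$, and so
\[
\tau_1=t^{2n\rho-1/3+o(1)}e^{-16t\kappa^3}.
\]
Since $2n\rho>1/3$, for large $C$ we can choose $X$ in this range with $C_1\tau_1=1$. Then $\kappa$ has the stated asymptotics, and $x=y^2/12t+12\kappa^2t$. By \eqref{sep}, $c_0=c_1=\frac12$. The limit in \eqref{limit} is $2\sech^2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Put $\kappa_0^3=(2n-1)(\log t)/48t$. Theorem \ref{thm:front} with $y=12k_0t$ gives $\liminf\kappa_0^{-2}\|u(t)\|_\infty\ge2$.

Conversely, take any sequence of points with $t\to\infty$. If $\delta$ is small, Proposition \ref{prop:away} gives $|u|\lesssim t^{-2/3}=o(\kappa_0^2)$ unless \eqref{core} holds for some $k_0\in Z$. By Proposition \ref{prop:bounds} we may also assume that $X\to\infty$ and $\kappa\lesssim\kappa_0$. Pass to a subsequence along which \eqref{limit} holds and $\kappa/\kappa_0$ converges. If the limit of $\kappa/\kappa_0$ is at most $1$, then \eqref{limit} gives $|u|\le(2+o(1))\kappa_0^2$. If it exceeds $1$, then
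\[
\tau_1\le\sigma^{2n-1}e^{-16t\kappa^3}\longrightarrow0,
\]
because $R\ge1/\sigma$. In that case $c_0=1$ by \eqref{sep}, and $u=o(\kappa_0^2)$.
\end{proof}

\subsection{Nonreal Exceptional Points}\label{sec:nonreal}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $k\in Z$ be nonreal and put $\lambda=\bar k$. The operator $1+G_k^*q$ has a null vector $\varphi\ne0$. Here $G_k^*$ is convolution with $\overline{G_k(-z)}$, which is again a Green's function of $i\diff_y+\diff_x^2$. Extend $\varphi=-G_k^*q\varphi$ to $\R^2$, and write $\varphi=e_\lambda m_0$. The partial Fourier transform of $e_\lambda^{-1}G_k^*$ is $O(e^{-2\imag\lambda\,|\xi||y|})$, so $\|m_0(\cdot,y)\|_{L^2}\lesssim\ang y^{-1/2}$.

Substituting $\Phi=e^{i\theta(\lambda)}m$ in \eqref{Lt} gives
\[
m_t=12(\imag\lambda)\,m_{xx}+(\text{skew terms with constant coefficients})+(\text{terms of order}\le1).
\]
For each $y$ this equation is well posed forward in time in every Sobolev space, and it is smoothing, uniformly in $y$. Hence the solution with data $m_0$ satisfies $m(t)\in L^4_yH^1_x\subset L^4(\R^2)$ for $t>0$. After conjugating away the skew terms, the backward uniqueness theorem \cite{LM} for the inequality $\|m_t-c\,m_{xx}\|_{L^2}\lesssim\|m\|_{H^1}$ shows that $m(t)\ne0$. By compatibility and forward uniqueness,
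\[
(\mathsf d+\diff_x^2+u)\,m=0,\qquad\mathsf d=i\diff_y+2i\lambda\diff_x,
\]
at each time $t>0$. In suitable real linear coordinates $\mathsf d$ is a multiple of $\bar\diff$.

We have $um\in L^2\cap L^{4/3}$ and $L^{4/3}\subset\dot H^{-1/2}$. Write $m=m_1+m_2$, where $m_1=-\mathsf d^{-1}(um)\in\dot H^{1/2}\subset L^4$. Then $m_2$ is obtained from $um$ by the Fourier multiplier
\[
\frac1{\eta+2\lambda\xi+\xi^2}-\frac1{\eta+2\lambda\xi}.
\]
The integral in $\eta$ of its fourth power is $O(\min(|\xi|,|\xi|^{-3}))$, so it belongs to $L^4(\R^2)$. By the Hausdorff-Young inequality, $\|m_2\|_4\lesssim\|um\|_2\le\|u\|_4\|m\|_4$.

Nachman, Regev and Tataru \cite[Theorem 1.1]{NRT} proved that
\[
\|f\|_{\dot H^{1/2}}\le C(\|Q\|_2)\,\|\bar\diff f+Q\bar f\|_{\dot H^{-1/2}}\qquad(f\in\dot H^{1/2},\ Q\in L^2).
\]
Apply this to $(\mathsf d+u)m_1=-um_2$, with $Q$ a multiple of $um_1/\bar m_1$. Since $\|u\|_2$ is conserved, $\|m_1\|_4\lesssim\|m_2\|_4$ uniformly in $t$. Thus $\|m\|_4\lesssim\|u\|_4\|m\|_4$, and so $1\lesssim\|u(t)\|_4^2\le\|u_0\|_2\|u(t)\|_\infty$.
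\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Z_\lambda$ be the exceptional set of $\lambda u_0$. By Lemma \ref{lem:G} it is empty for small $\lambda$, and uniformly bounded for bounded $\lambda$. For large $\lambda$ the energy is negative. Then $\|u\|_2^2\|u(t)\|_\infty\ge\int u^3$ is bounded below, and $Z_\lambda\ne\emptyset$ by Theorem \ref{thm:main}(i). So there is a least $\lambda_*>0$ with $Z_{\lambda_*}\ne\emptyset$.

The kernel of $G_k^*G_k$ has at most a logarithmic singularity, so $G_k$ belongs to the Schatten class of order four. The regularized determinant $\det_4(1+\lambda G_kq)$ is entire in $(k,\lambda)$. By Hurwitz's theorem, a nonreal point of $Z_{\lambda_*}$ would persist for $\lambda$ slightly less than $\lambda_*$. Hence $Z_{\lambda_*}\subset\R$.
\end{proof}

\appendix

\section{Derivatives of Airy Functions}\label{app}

\begin{lemma}\label{lem:Airy}
Fix $N$, and consider complex polynomials of degree less than $N$.
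\begin{enumerate}[(i)]
\item Let $\ell_0=\frac12\ang X$ for $X\le0$ and $\ell_0=\frac12\ang X^{-1/2}$ for $X\ge0$. If $g=P(\diff)\Ai$ and $m\le2$, then
\[
|g^{(m)}(X)|^2\le C_N\,\frac{\ang X^m}{\ell_0}\int_X^{X+\ell_0}|g|^2 .
\]
The same holds for $\Bi$, with the interval $(X-\ell_0,X)$.
\item Let $\mathsf D=-X^{-1/2}\diff$, where $X\to+\infty$ is regarded as a parameter. Let $0<|\epsilon|\le1$, and let $P_1,\dots,P_j$ have bounded coefficients. The Gram determinant in $L^2(X,\infty)$ of the functions $P_\nu(\epsilon(\mathsf D-1))\Ai$ is
\[
\bigl(c_j|\Wr(P_1,\dots,P_j)(0)|^2+o(1)\bigr)\Bigl(\frac{|\epsilon|}{X^{3/2}}\Bigr)^{j(j-1)}\Bigl(\int_X^\infty\Ai^2\Bigr)^j,
\]
where $c_j>0$ depends only on $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the variable as $X'=X(1+\zeta)$, and first let $X\to+\infty$. The asymptotic expansion of $\Ai$ holds in a complex sector and may be differentiated. Therefore
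\[
\frac{P(\mathsf D)\Ai(X')}{\Ai(X')}\longrightarrow P\bigl(\sqrt{1+\zeta}\bigr)
\]
uniformly for complex $|\zeta|\le\frac12$ and bounded $P$. For real $\zeta\ge0$ the quotient is $O((1+\zeta)^{N/2})$. Consider the linear map which sends $P$ to the Taylor polynomial in $\zeta$, of degree less than $N$, of this quotient. It converges to an invertible triangular map, which sends $(\omega-1)^m$ to $(\zeta/2)^m+O(\zeta^{m+1})$. So there is a basis $\pi_0,\dots,\pi_{N-1}$, converging as $X\to\infty$, with
\[
\pi_m(\mathsf D)\Ai(X')=\Ai(X')\bigl(\zeta^m+O(\zeta^N)\bigr).
\]
Put $X'=X+sX^{-1/2}$, so that $\zeta=sX^{-3/2}$. Then
\begin{equation}\label{basis}
X^{3m/2}\,\frac{\pi_m(\mathsf D)\Ai(X')}{\Ai(X)}\longrightarrow s^me^{-s},
\end{equation}
locally uniformly for $s\in\C$ and in $L^2(0,\infty)$. The limits are linearly independent. This proves (i) for large positive $X$. For $\Bi$ the same argument gives the local limits $s^me^s$.

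For (ii), the exterior product of the polynomials $P_\nu(\epsilon(\omega-1))$ is $\epsilon^{j(j-1)/2}$ times a bounded tensor. The coefficient of $1\wedge(\omega-1)\wedge\dots\wedge(\omega-1)^{j-1}$ in this tensor is a fixed nonzero multiple of the Wronskian. By triangularity, the same is true up to $o(1)$ of its coefficient of $\pi_0\wedge\dots\wedge\pi_{j-1}$. By \eqref{basis}, every other product of the $\pi_m$ contributes a norm which is smaller by a factor $O(X^{-3/2})$. This gives (ii).

Next let $X\to-\infty$, and write $g=P(|X|^{-1/2}\diff)\Ai$ with $P$ of norm one. Then $|g^{(m)}(X)|^2\lesssim|X|^{m-1/2}$. By the oscillatory asymptotics of $\Ai$ and the Riemann-Lebesgue lemma, $|X|^{1/2}\ell_0^{-1}\int_X^{X+\ell_0}|g|^2$ converges, uniformly in $P$, to a positive multiple of
\[
\int_{-1/2}^0\Bigl(\bigl|P(i\sqrt{1+\zeta})\bigr|^2+\bigl|P(-i\sqrt{1+\zeta})\bigr|^2\Bigr)\frac{d\zeta}{\sqrt{1+\zeta}} .
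\]
This form is positive definite, which proves (i) for large negative $X$. For $\Bi$ the integral is over $(0,\frac12)$.

These asymptotics also show that $P(\diff)\Ai$ and $P(\diff)\Bi$ are nonzero entire functions when $P\ne0$. For bounded $X$, part (i) therefore follows by compactness.
\end{proof}

\end{document}
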